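\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Ergodicity uniformly in the viscosity]{Ergodicity of the 2D Euler and Navier--Stokes equations with weak friction, uniformly in the viscosity}
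\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Navier--Stokes and Euler equations on the torus with linear friction, driven by bounded random kicks. For arbitrarily weak friction and an open and dense set of forcing spectra, we prove that there is a unique invariant measure and that it attracts every bounded initial vorticity exponentially fast. The constants do not depend on the viscosity $\nu\in[0,1]$, and the Euler equations $\nu=0$ are included. Forcings with finitely many Fourier modes are dense in this set. The proof has two ingredients. The first is a mean square version of the determining modes property, which makes no use of viscosity. The second is a bound on the probability that the flow brings a small-scale perturbation back to larger scales. It comes from the preservation of area and the action of two weakly forced modes of high frequency.
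\end{abstract}

\maketitle

\section{Introduction}

This article concerns the long-time statistics of a two-dimensional fluid at large or infinite Reynolds number. The model is
\begin{equation}\label{e:NS}
\partial_t u+(u\cdot\nabla)u=\nu\Delta u-\alpha u-\nabla p+f,\qquad \dv u=0,
\end{equation}
on the torus, with viscosity $\nu\ge0$, friction $\alpha>0$ and a random force $f$. The friction removes the energy that the inverse cascade carries to large scales. One can then keep $\alpha$ and $f$ fixed and let $\nu\to0$, which is the usual setting for the enstrophy cascade \cite{BE12,CR07,GSV15}. The physical theory takes for granted that there is a single statistical steady state in this limit, and that the time needed to reach it does not grow with the Reynolds number.

For each fixed $\nu>0$, ergodicity is well understood. After the first results for forcings that act on all unstable modes \cite{KS00,BKL01,EMS01,MY02}, Hairer and Mattingly \cite{HM06,HM08} proved uniqueness and exponential mixing under a condition on the forcing that does not involve $\nu$. See \cite{KNS20} for bounded noise and \cite{KS12} for a general account. All of these proofs use the Laplacian to contract the small scales, so that only finitely many directions have to be controlled. The number of these directions diverges as $\nu\to0$. The proofs therefore give no uniform bound on the mixing time and do not apply to the Euler equations.

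Weaker regularizations are treated in \cite{CGV14,GMR17}, and the dependence of the spectral gap on $\nu$ is known for finite-dimensional truncations \cite{BL21}. For the damped Euler equations, invariant measures were constructed in \cite{BF20}, and exponential mixing under bounded noise is the subject of the recent preprint \cite{BFZ26}. To the best of our knowledge, neither uniqueness for $\nu=0$ nor a rate independent of $\nu$ was known when the friction is weak compared with the force.

The obstacle in that regime is the following. In the energy norm, the linearized Euler equations amplify perturbations of arbitrarily high frequency at the rate at which the flow stretches material lines \cite{FV91,Vis96}. Friction damps them only at rate $\alpha$, so there are potentially infinitely many unstable directions. In the enstrophy norm the linearization involves the gradient of the vorticity, which is not expected to be a function when $\alpha$ is small \cite{NOAG00}.

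We overcome this obstacle for forces that consist of bounded random kicks. For every $\alpha>0$ and a generic forcing spectrum, we prove exponential mixing with constants independent of $\nu\in[0,1]$. No smallness is required of the force. It follows that the invariant measures of the Navier--Stokes equations converge, at a polynomial rate, to the unique invariant measure of the Euler equations. Our hypotheses on the force are more restrictive than those of \cite{HM06}. It is not white in time, it has to contain two weak modes of high frequency, and the number of forced modes depends on $\alpha$, though not on $\nu$.

The main new point is that the high-frequency instability disappears in mean square. A wave packet gains energy only when the flow shortens its wave vector. Because the flow preserves area, the gains and losses cancel exactly on averaging over the direction of the packet. This cancellation is classical for random linear flows \cite{ZRMS84,BS88}, and it underlies the use of the energy norm in \cite{CM23} for transport noise. With an additive force, the difficulty is to randomize the direction of the packet without changing the flow that will later act on it. We show that a weak forcing at a single high wave number does this. The use of a very small noise to keep a vector away from a contracting direction is in the spirit of \cite{Kif81,BXY17}.

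Section~\ref{s:setup} contains the precise setting and the main results. Section~\ref{s:abstract} gives a criterion for mixing in terms of modes that are determining in mean. Section~\ref{s:main} verifies the criterion for \eqref{e:NS}. Open questions are collected in Section~\ref{s:disc}, and the a priori estimates are proved in the appendix.

\section{Setup and main results}\label{s:setup}

Let $\TT=\mathbb R^2/2\pi\mathbb Z^2$. We write $a^\perp=(-a_2,a_1)$, $a\times b=a^\perp\cdot b$ and $(\nabla u)_{ij}=\partial_ju_i$. The velocity is recovered from the vorticity $w$ by $u=\K w=\nabla^\perp\Delta^{-1}w$, where $\Delta^{-1}$ discards the mean. The equation we consider is
\begin{equation}\label{e:vort}
\partial_tw+u\cdot\nabla w=\nu\Delta w-\alpha w+\sum_{n\ge1}\eta_n\,\delta(t-n).
\end{equation}
Thus the fluid evolves freely between integer times, and $\eta_n$ is added to its vorticity at time $n$. Any other period between kicks reduces to this one by scaling.

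Let $\mathbb Z^2_+$ be the set of $k\in\mathbb Z^2$ with $k_2>0$, or with $k_2=0$ and $k_1>0$. The kicks are
\begin{equation}\label{e:kick}
\eta_n(x)=\sum_{k\in\mathbb Z^2_+}q_k\re\bigl(z_{k,n}e^{ik\cdot x}\bigr).
\end{equation}
The $z_{k,n}$ are independent complex random variables with a common law, fixed throughout. We assume that this law has a Lipschitz density on $\mathbb C$, and that its support lies in the closed unit disc and contains $0$. The \emph{spectrum} $q$ belongs to the complete metric space
\[
\A=\Bigl\{q:\mathbb Z^2_+\to[0,\infty)\ :\ \|q\|=\sum_k q_k\log(2+|k|)<\infty\Bigr\}.
\]

The phase space is the set $L^\infty_0$ of bounded functions with mean zero, on which \eqref{e:vort} is globally well posed for every $\nu\ge0$ \cite{Yud63,MP94}. We give it the energy distance $\|w\|_{-1}=\|\K w\|_{L^2}$ and the corresponding Borel structure, and $\Lip\varphi$ refers to this distance. The states $w_n=w(n^+)$ form a Markov chain, whose transition operators we denote by $\mathcal P_n$. Fix $\alpha_0\in(0,1]$, as small as desired.

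\begin{definition}\label{d:mix}
A spectrum $q$ is \emph{uniformly mixing} if there are $C,c>0$ with the following property. For all $\alpha\in[\alpha_0,\alpha_0^{-1}]$ and $\nu\in[0,1]$, equation \eqref{e:vort} has a unique invariant probability measure $\mu_{\alpha,\nu}$ on $L_0^\infty$, and
\begin{equation}\label{e:mix}
\Bigl|\mathcal P_n\varphi(w)-\int\varphi\,d\mu_{\alpha,\nu}\Bigr|\le C\,(1+\|w\|_\infty)\,e^{-cn}\Lip\varphi
\end{equation}
for all $w\in L^\infty_0$, all $n\ge0$ and all Lipschitz functions $\varphi$.
\end{definition}

\begin{theorem}\label{t:generic}
For every $\alpha_0\in(0,1]$, the uniformly mixing spectra contain an open and dense subset of $\A$.
\end{theorem}

This follows from a more explicit statement. Given $\bar q\in\A$, $\sigma>0$ and an integer $N$, let $q^N$ be the spectrum obtained from $\bar q$ by resetting the amplitudes of the modes $(N,0)$ and $(0,N)$ to $N^{-\sigma}$. We call these two modes the \emph{ripple}. Note that $q^N\to\bar q$ in $\A$ as $N\to\infty$.

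\begin{theorem}\label{t:explicit}
Assume that $\sum_k|k|\bar q_k<\infty$. There is $\sigma>0$, depending only on $\alpha_0$ and $\|\bar q\|$, such that the following holds for all sufficiently large $N$. There exist $N_1$ and a neighbourhood $\mathcal U$ of $q^N$ in $\A$ such that every $q\in\mathcal U$ with $q_k>0$ for all $|k|\le N_1$ is uniformly mixing.
\end{theorem}

\begin{corollary}\label{c:limit}
For all $q$ in a dense $G_\delta$ subset of $\A$, the following holds for every $\alpha>0$. The damped Euler equations have a unique invariant measure $\mu_{\alpha,0}$, it is exponentially mixing, and there are $C,b>0$ such that
\[
\Bigl|\int\varphi\,d\mu_{\alpha,\nu}-\int\varphi\,d\mu_{\alpha,0}\Bigr|\le C\nu^{b}\Lip\varphi,\qquad \nu\in[0,1].
\]
\end{corollary}

\begin{remark}
If the law of $z_{k,n}$ is rotation invariant, then the force is statistically homogeneous. By uniqueness, so is $\mu_{\alpha,\nu}$.
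\end{remark}

\begin{example}
Take $\bar q_k=\Lambda e^{-|k|}$ with any $\Lambda>0$. Then $q^N$ is uniformly mixing for all large $N$, and the kicks are real analytic.
\end{example}

\begin{example}
Let $\bar q$ be any spectrum with finite support, for instance that of the four-dimensional forcing in \cite{HM06}. Add the ripple, and give arbitrarily small positive amplitudes to the remaining modes with $|k|\le N_1$. The result is a finite-dimensional force, as close to the original one as we please, which is mixing at a common rate for all $\nu\in[0,1]$.
\end{example}

\section{An abstract ergodic result}\label{s:abstract}

The criterion of this section is a variant of the coupling arguments in \cite{KS01,MY02,HMS11}. Those arguments are usually applied with a pathwise contraction of the high modes, as in \cite{FP67}. We need a contraction that holds only on average and only after several steps.

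Let $H$ be a separable Hilbert space, $\pi$ an orthogonal projection of finite rank, and $\X\subset\Y$ bounded Borel subsets of $H$. Consider a chain $w_n=S(w_{n-1})+\eta_n$ that leaves both $\X$ and $\Y$ invariant. The $\eta_n$ are independent and identically distributed, and $\pi\eta_n$ is independent of $(1-\pi)\eta_n$. In the following conditions, $w_n$ and $\tilde w_n$ are driven by the same kicks and start from arbitrary points $w_0\in\Y$ and $\tilde w_0\in\X$.

\begin{itemize}
\item[\bf B1.] One has $\|S(w_0)-S(\tilde w_0)\|\le K\|w_0-\tilde w_0\|$.
\item[\bf B2.] For $h\in\pi H$, the total variation distance between the laws of $\pi\eta_1$ and $\pi\eta_1+h$ is at most $K\|h\|$.
\item[\bf B3.] If $\pi w_0=\pi\tilde w_0$, then $\E\|w_\tau-\tilde w_\tau\|\le\frac14\|w_0-\tilde w_0\|$.
\item[\bf B4.] One has $\Prob\bigl(\|w_{m\tau}-\tilde w_{m\tau}\|\le 1/(4K)\bigr)\ge p$.
\end{itemize}

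\begin{theorem}\label{t:abstract}
Assume that {\bf B1}--{\bf B4} hold for some $K\ge1$, $p>0$ and positive integers $\tau,m$. Then
\[
|\mathcal P_n\varphi(w)-\mathcal P_n\varphi(\tilde w)|\le Ce^{-cn}\Lip\varphi,\qquad w\in\Y,\ \tilde w\in\X,
\]
where $C,c>0$ depend only on $K,p,\tau,m$ and the diameter of $\Y$.
\end{theorem}

\begin{proof}
Set $d(w,\tilde w)=1\wedge K\|w-\tilde w\|$ if $\pi w=\pi\tilde w$, and $d(w,\tilde w)=1$ otherwise. A \emph{run of length $n$} is the following coupling of $n$ steps. The first $n-1$ kicks are the same for both chains. For the last kick, the components in $(1-\pi)H$ are the same, and those in $\pi H$ are coupled so as to maximize the probability that $\pi w_n=\pi\tilde w_n$.

Put $\Delta_n=S(w_{n-1})-S(\tilde w_{n-1})$. This is the difference that the chains would have at time $n$ with identical kicks. By {\bf B2}, the last step fails with conditional probability at most $K\|\Delta_n\|$. When it succeeds, $w_n-\tilde w_n=(1-\pi)\Delta_n$. Hence
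\begin{equation}\label{e:run}
\E\, d(w_n,\tilde w_n)\le\E\bigl(1\wedge2K\|\Delta_n\|\bigr).
\end{equation}

If $d(w_0,\tilde w_0)<1$, then {\bf B3} and \eqref{e:run} show that a run of length $\tau$ at least halves $d$ in expectation. Since $d\le1$, such a run never increases $d$ in expectation. So in this case $m$ successive runs of length $\tau$ at least halve it. If $d(w_0,\tilde w_0)=1$, we use a single run of length $m\tau$, and {\bf B4} gives $\E\,d\le1-p/2$.

In both cases $m\tau$ steps contract $d$ by the factor $1-p/2$ in expectation. Iterate this coupling, note that $\|w-\tilde w\|\le Cd(w,\tilde w)$ on $\Y$, and use {\bf B1} for the intermediate times.
\end{proof}

\section{Application to the Euler and Navier--Stokes equations}\label{s:main}

From now on $\bar q$ is fixed as in Theorem~\ref{t:explicit}, $\alpha\in[\alpha_0,\alpha_0^{-1}]$, and $M=\|\bar q\|+2$. The letters $C$ and $c$ denote positive constants that may depend on $\alpha_0$, $\bar q$ and the law of the $z_{k,n}$. Unless stated otherwise, they do not depend on $N$ or $\nu$.

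We first describe the sets to which Theorem~\ref{t:abstract} will be applied. A function $f$ \emph{has modulus} $\omega$ if $|f(x)-f(y)|\le\omega(|x-y|)$. For bounded nondecreasing $\omega$ we write
\[
|\omega|=\sup\omega+\int_0^1\omega(r)\,\frac{dr}r .
\]
Every kick has modulus $\omega_q(r)=\sum_kq_k\min(2,|k|r)$, and $|\omega_q|\le C\|q\|$. For constants $\gamma$ and $R$ to be chosen, put
\[
\Theta_0(r)=10r^\gamma,\qquad\Theta_1(r)=\min\bigl(\Theta_0(r),e^Rr\bigr),\qquad
\Omega^i_q=\sum_{a\ge0}e^{-\alpha_0a}\,\omega_q\circ\Theta_i^a ,
\]
where $\Theta_i^a$ is the $a$-th iterate. Let $\mathcal B$ be the closed ball of radius $M_1=2M/(1-e^{-\alpha_0})$ in $L_0^\infty$, and set
\begin{align*}
\X_q&=\{w\in\mathcal B:\ w\text{ has modulus }\Omega^1_q\},\\
\Y_{q,a}&=\{w\in\mathcal B:\ w=w'+w'',\ w'\text{ has modulus }\Omega_q^0,\ \|w''\|_\infty\le M_1e^{-\alpha_0a}\}.
\end{align*}
Then $\X_q\subset\Y_{q,a+1}\subset\Y_{q,a}\subset\Y_{q,0}=\mathcal B$.

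\begin{lemma}\label{l:apriori}
One can choose $\gamma\in(0,1)$ and $R\ge2$, depending only on $\alpha_0$ and $M$, such that the following holds whenever $\|q\|\le M$, $\nu\in[0,1]$ and $|z_{k,n}|\le1$.
\begin{enumerate}
\item The ball $\mathcal B$ is invariant, and $\|w_n\|_\infty\le e^{-\alpha_0n}\|w_0\|_\infty+M_1/2$ for every $w_0\in L_0^\infty$.
\item If $w_0\in\Y_{q,a}$, then $w_n\in\Y_{q,a+n}$. At every time $t$, the function $w(t)$ is within $M_1e^{-\alpha_0a}$ in $L^\infty$ of a function with modulus $\Omega_q^0\circ\Theta_0$.
\item If $w_0\in\X_q$, then $w_n\in\X_q$. At every time $t$, the function $w(t)$ has modulus $\Omega^1_q(e^R\,\cdot\,)$, and $\|\nabla u(t)\|_\infty\le R$.
\end{enumerate}
Moreover, $|\Omega^1_q|+\sup\Omega_q^0\le C\|q\|$ for every $q\in\A$.
\end{lemma}

The proof is given in Appendix~\ref{s:app}. We now fix the remaining parameters:
\begin{equation}\label{e:param}
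s=\frac{\alpha_0}{2R}\le\frac14,\qquad\sigma=\frac s{25},\qquad\phi=N^{-\sigma},\qquad L=\log N,\qquad\ell=\Bigl\lceil\frac4{\alpha_0}\log L\Bigr\rceil .
\end{equation}
Let $\tau$ be the smallest multiple of $\ell$ that is at least $4\sigma L/\alpha_0$. For large $N$ we have $\|q^N\|\le M-1$ and
\begin{equation}\label{e:scales}
\phi^{-1}\le e^{\alpha_0\tau/4},\qquad e^{R\tau}\le N^{1/10},\qquad e^{R\ell}\le L^C .
\end{equation}
Let $\pi_n$ be the projection onto the Fourier modes with $|k|\le n$. The central estimate of the paper says that a number of modes independent of $\nu$ is determining in mean square.

\begin{proposition}\label{p:det}
For every sufficiently large $N$ there are $N_1$, $a_1$ and a neighbourhood $\mathcal U$ of $q^N$ with the following property. Let $q\in\mathcal U$, $\alpha\in[\alpha_0,\alpha_0^{-1}]$ and $\nu\in[0,1]$. If $w_0\in\Y_{q,a_1}$ and $\tilde w_0\in\X_q$ satisfy $\pi_{N_1}w_0=\pi_{N_1}\tilde w_0$, then the solutions driven by the same kicks obey
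\[
\E\|w_\tau-\tilde w_\tau\|_{-1}^2\le\tfrac1{16}\|w_0-\tilde w_0\|_{-1}^2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{t:generic} and~\ref{t:explicit}]
Shrink $\mathcal U$ so that it is open and $\|q\|\le M$ on it. Let $q\in\mathcal U$ satisfy $q_k>0$ for $|k|\le N_1$. We apply Theorem~\ref{t:abstract} in $H^{-1}$, with $\pi=\pi_{N_1}$, $\X=\X_q$ and $\Y=\Y_{q,a_1}$. Here the constants may depend on $q$, but not on $\alpha$ or $\nu$.

Condition {\bf B1} is the energy estimate for the difference of two solutions, since $\|\nabla\tilde u\|_\infty\le R$. Condition {\bf B2} holds because $\pi\eta_1$ has a Lipschitz density with compact support. Condition {\bf B3} follows from Proposition~\ref{p:det}. For {\bf B4}, note that for every $\eps>0$ the first $m\tau$ kicks are all bounded by $\eps$ with positive probability. On that event both solutions are bounded by $e^{-\alpha_0m\tau}M_1+\eps/(1-e^{-\alpha_0})$ at time $m\tau$.

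The set $\X_q$ is compact and the chain is Feller on it, so it carries an invariant measure $\mu_{\alpha,\nu}$. Integrating the bound of Theorem~\ref{t:abstract} over $\tilde w$ gives \eqref{e:mix} for $w\in\Y_{q,a_1}$. By Lemma~\ref{l:apriori}, a solution starting at any $w\in L_0^\infty$ enters this set within $\alpha_0^{-1}\log(1+\|w\|_\infty)+a_1+C$ steps. We may assume $c\le\alpha_0$, and \eqref{e:mix} follows for all $w$. It implies uniqueness, and Theorem~\ref{t:explicit} is proved.

The set of spectra just treated is open, and $q^N$ lies in its closure. Since $q^N\to\bar q$ and the admissible $\bar q$ are dense in $\A$, Theorem~\ref{t:generic} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:limit}]
Intersect the open dense sets obtained for $\alpha_0=1,\frac12,\frac13,\dots$. Let $w^\nu$ and $w^0$ start from $0$ with the same kicks. Both have bounded velocity gradients by Lemma~\ref{l:apriori}, so the energy estimate gives $\|w_n^\nu-w_n^0\|_{-1}\le Ce^{Cn}\sqrt\nu$. Combine this with \eqref{e:mix}, taking $n$ to be a small multiple of $\log(1/\nu)$.
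\end{proof}

\subsection{Motivating discussion}

This subsection is heuristic, apart from \eqref{e:liouville} and the statement of Proposition~\ref{p:wave}. At high frequency, the difference of two vorticities is transported like a passive scalar. A wave packet moves along a particle trajectory $X_t$, and its wave vector solves
\begin{equation}\label{e:k}
\dot k_t=-A(t)^Tk_t,\qquad A(t)=\nabla u(t,X_t).
\end{equation}
If $|k_0|=1$, its energy is multiplied by $e^{-2\alpha t}|k_t|^{-2}$.

Write $e(\theta)=(\cos\theta,\sin\theta)$. A matrix $G$ of determinant one acts on angles by a circle diffeomorphism $T$, and
\begin{equation}\label{e:liouville}
T'(\theta)=|Ge(\theta)|^{-2}.
\end{equation}
In particular, the average of $|k_t|^{-2}$ over the initial direction equals one, however strong the stretching is. If that direction were spread out independently of the future flow, any positive friction would suffice.

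Kicks at large scales do move the direction, but they also change the future flow by a comparable amount. The ripple has a velocity of size $\phi/N$ and a velocity gradient of size $\phi$. It therefore turns directions by an angle of order $\phi$, while the large scales do not feel it for a time of order $R^{-1}\log N$. Spreading the direction over an angle $\phi$ only, rather than over the whole circle, costs a factor $\phi^{-1}$. Friction repays this factor in a time of order $\alpha^{-1}\log\phi^{-1}$. The two times are compatible when $\sigma$ is small, and this leads to the following bound.

\begin{proposition}\label{p:wave}
Let $N$ be sufficiently large, $q=q^N$, $\nu=0$ and $w_0\in\X_q$. For every starting point $X_0\in\TT$ and every unit vector $k_0$, the solution of \eqref{e:k} satisfies
\[
\E|k_\tau|^{-2}\le e^{\alpha_0\tau}.
\]
\end{proposition}

We deduce Proposition~\ref{p:det} from this bound in Section~\ref{s:high}. The bound itself is proved in Sections~\ref{s:ripple} and~\ref{s:wave}.

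\subsection{Preliminary calculations}

We use three standard facts. First, if $f$ has modulus $\omega$, then
\begin{equation}\label{e:dini}
\|\nabla\K f\|_\infty\le C\bigl(\|f\|_\infty+|\omega|\bigr).
\end{equation}
This follows from the singular integral representation of $\nabla\K$. Its kernel is $O(|y|^{-2})$, with gradient $O(|y|^{-3})$.

Second, let $X_{t_0,t}$ be the flow of $dX=u(t,X)\,dt+\sqrt{2\nu}\,dB$. Here $B$ is an auxiliary planar Brownian motion, the same for all starting points, with expectation $\hat\E$. The maps $X_{t_0,t}$ preserve area. The solution operator of $\partial_tf+u\cdot\nabla f=\nu\Delta f$ is
\begin{equation}\label{e:FK}
S_{t_0,t}f=\hat\E\bigl[f\circ X_{t_0,t}^{-1}\bigr].
\end{equation}
The noise cancels from the difference of two trajectories. So if $\|\nabla u\|_\infty\le R$, then $X_{t_0,t}$ and its inverse have Lipschitz constant at most $e^{R(t-t_0)}$. By duality, the norm of $S_{t_0,t}$ on $H^{-1}$ obeys the same bound.

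Third, we use the existence of microlocal defect measures \cite{Tar90,Ger91}. If $f_j\rightharpoonup0$ in $L^2(\TT)$ and $\|f_j\|_{L^2}=1$, then along a subsequence there is a probability measure $\lambda$ on $\TT\times S^1$ such that
\begin{equation}\label{e:defect}
\int\chi\,|a(D)f_j|^2\,dx\to\int\chi(x)|a(e)|^2\,\lambda(dx,de).
\end{equation}
This holds for all continuous $\chi$ and all smooth $a$ on $S^1$, where $a(D)$ multiplies the $k$-th Fourier coefficient by $a(k/|k|)$.

\begin{lemma}\label{l:compose}
Let $f_j$ have mean zero and satisfy \eqref{e:defect}, and put $\xi_j=(-\Delta)^{1/2}f_j$. Let $X^j$ and $X$ be area-preserving $C^1$ diffeomorphisms with $X^j\to X$ in $C^1$. Then
\[
\limsup_{j\to\infty}\|\xi_j\circ(X^j)^{-1}\|_{-1}^2\le\int|DX(x)^{-T}e|^{-2}\,\lambda(dx,de).
\]
\end{lemma}

\begin{proof}
For any vector field $V$ one has
\begin{equation}\label{e:piola}
(\dv V)\circ X^{-1}=\dv\bigl((DX\,V)\circ X^{-1}\bigr),
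\end{equation}
so that $\|(\dv V)\circ X^{-1}\|_{-1}\le\|DX\,V\|_{L^2}$.

Take a smooth partition of unity $\{\chi_i\}$ such that $DX$ is within $\eps$ of a constant value $F_i$ of $DX$ on the support of $\chi_i$. Define $V_{i,j}=a_i(D)f_j$ with the vector-valued symbol
\[
a_i(e)=-\sqrt{-1}\,\frac{(F_i^TF_i)^{-1}e}{|F_i^{-T}e|^2}.
\]
Then $\dv V_{i,j}=\xi_j$ and $|F_ia_i(e)|=|F_i^{-T}e|^{-1}$.

Let $V_j=\sum_i\chi_iV_{i,j}$. The function $\dv V_j-\xi_j=\sum_i\nabla\chi_i\cdot V_{i,j}$ tends to zero weakly in $L^2$, hence strongly in $H^{-1}$. It remains so after composition with $(X^j)^{-1}$. By convexity and \eqref{e:defect},
\[
\limsup_j\|DX^jV_j\|_{L^2}^2\le\limsup_j\sum_i\int\chi_i|DX^jV_{i,j}|^2\le\sum_i\int\chi_i|F_i^{-T}e|^{-2}\,d\lambda+C\eps ,
\]
with $C$ depending only on $X$. Let $\eps\to0$.
\end{proof}

\subsection{Contraction of the high modes: Proof of Proposition~\ref{p:det}}\label{s:high}

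Fix $N$ so large that Proposition~\ref{p:wave} holds and $e^{-\alpha_0\tau}<1/16$. In this subsection constants may depend on $N$. Write $q=q^N$ and suppose that the conclusion fails. Then there are spectra $q^{(j)}\to q$, parameters $\alpha_j,\nu_j$, and distinct initial conditions
\[
w_0^j\in\Y_{q^{(j)},j},\qquad\tilde w_0^j\in\X_{q^{(j)}},\qquad\pi_j(w_0^j-\tilde w_0^j)=0,
\]
such that $\xi^j=(w^j-\tilde w^j)/\|w_0^j-\tilde w_0^j\|_{-1}$ satisfies $\E\|\xi^j(\tau)\|_{-1}^2>1/16$.

The moduli depend linearly on the spectrum. Hence $\Omega^i_{q^{(j)}}\le\Omega^i_q+\Omega^i_{|q^{(j)}-q|}$, and the last term is controlled by the final statement of Lemma~\ref{l:apriori}. In particular, the functions $\tilde w^j(t)$ are equicontinuous. So are the $\nabla\tilde u^j(t)$, by \eqref{e:dini} applied to $\tilde w^j(t,\cdot+h)-\tilde w^j(t,\cdot)$.

Passing to a subsequence, we may assume that $\alpha_j\to\alpha$, $\nu_j\to\nu$, and $\tilde w_0^j\to\tilde w_0\in\X_q$ uniformly. We may also assume that $(-\Delta)^{-1/2}\xi^j(0)$, which tends weakly to zero, has a defect measure $\lambda$. This measure is deterministic. We now fix a realization of the $z_{k,n}$.

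\smallskip
\emph{Reduction to a passive scalar.} The kicks cancel in $\xi^j$, and
\[
\partial_t\xi^j+\tilde u^j\cdot\nabla\xi^j=\nu_j\Delta\xi^j-\alpha_j\xi^j-\dv(w^j\,\K\xi^j).
\]
Let $S^j$ be the operator \eqref{e:FK} for $\tilde u^j$ and $\nu_j$, and put $p^j(t)=e^{-\alpha_jt}S^j_{0,t}\xi^j(0)$. Since $\|\dv(w^j\K f)\|_{-1}\le M_1\|f\|_{-1}$, the formula of Duhamel and Gronwall's lemma give
\begin{equation}\label{e:duhamel}
\|\xi^j(\tau)\|_{-1}\le C,\qquad\|\xi^j(\tau)-p^j(\tau)\|_{-1}\le C\int_0^\tau\|\dv(w^j\K p^j)\|_{-1}\,dt ,
\end{equation}
with a deterministic constant $C$.

For smooth $\psi$, the functions $\hat\E[\psi\circ X^j_{0,t}]$ have bounded and equicontinuous gradients, so they form a precompact set in $H^1$. Therefore $p^j(t)\rightharpoonup0$ in $H^{-1}$, and $p^j(t)\to0$ in $H^{-2}$. Let $w^j_r$ be the mollification of $w^j$ at scale $r$. Since $\K p^j$ is divergence free,
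\[
\|\dv(w^j\K p^j)\|_{-1}\le\|w^j-w^j_r\|_\infty\|p^j\|_{-1}+C_r\|p^j\|_{H^{-2}}.
\]
By Lemma~\ref{l:apriori}(2), $\limsup_j\|w^j-w_r^j\|_\infty$ tends to zero with $r$. Hence the integral in \eqref{e:duhamel} tends to zero as $j\to\infty$, and it suffices to estimate $p^j(\tau)$.

\smallskip
\emph{The case $\nu>0$.} The energy estimate in $H^{-1}$ bounds $\nu_j\int_0^\tau\|p^j\|_{L^2}^2\,dt$, and $\|p^j(t)\|_{L^2}$ is nonincreasing. Thus $p^j(\tau)$ is bounded in $L^2$. As it tends weakly to zero, it tends to zero in $H^{-1}$.

\smallskip
\emph{The case $\nu=0$.} Let $\tilde w$ be the inviscid solution with friction $\alpha$, spectrum $q$ and initial condition $\tilde w_0$, and let $X_t$ be its flow. The energy estimate gives $\tilde u^j\to\tilde u$ in $L^2$, uniformly on $[0,\tau]$. By equicontinuity of the gradients, the convergence holds in $C^1$. Hence $X^j_{0,\tau}\to X_\tau$ in $C^1$ for almost every path of $B$. Jensen's inequality in \eqref{e:FK}, the reverse Fatou lemma and Lemma~\ref{l:compose} yield
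\[
\limsup_j\|p^j(\tau)\|_{-1}^2\le e^{-2\alpha\tau}\int|DX_\tau(x)^{-T}e|^{-2}\,\lambda(dx,de).
\]
The vector $DX_t(x)^{-T}e$ is the solution of \eqref{e:k} with $X_0=x$ and $k_0=e$.

\smallskip
Finally we take the expectation over the kicks. The first bound in \eqref{e:duhamel} allows us to use the reverse Fatou lemma again. By Fubini's theorem and Proposition~\ref{p:wave}, in both cases
\[
\limsup_j\E\|\xi^j(\tau)\|^2_{-1}\le e^{-2\alpha\tau}e^{\alpha_0\tau}<\tfrac1{16}.
\]
This is a contradiction. \qed

\subsection{The effect of the ripple}\label{s:ripple}

For the rest of Section~\ref{s:main} we take $\nu=0$, $q=q^N$ and $w_0\in\X_q$, and we fix $X_0$. We always assume that $N$ is large. The two lemmas of this subsection are deterministic and hold for all values $|z_{k,n}|\le1$.

We have $\omega_q(r)\le C\min(1,r)+4\phi\min(1,Nr)$ and $\Theta_1^a(r)\le e^{Ra}r$. Since $Rs=\alpha_0/2$, summing over $a$ shows that the kicks and all the $w(t)$ have modulus $C\Omega_*$, where
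\begin{equation}\label{e:omegastar}
\Omega_*(r)=r^s+\phi\min\bigl(1,(Nr)^s\bigr).
\end{equation}
Splitting the integral in \eqref{e:dini} at $r=N^{-4/s}$ gives
\begin{equation}\label{e:log}
\|\nabla\K f\|_\infty\le CL\|f\|_\infty+N^{-1}\qquad\text{whenever }\|f\|_{C^s}\le N^2 .
\end{equation}

Let $\bar w$ be the solution with the same initial condition and the same kicks as $w$, except that all ripple coefficients are set to zero. Define $\bar u$, $\bar X_t$ and $\bar A(t)$ accordingly, with $\bar X_0=X_0$. The first lemma says that the ripple has little effect up to time $\tau$.

\begin{lemma}\label{l:coarse}
One has $|A(t)-\bar A(t)|\le CL\phi$ for all $t\le\tau$.
\end{lemma}

\begin{proof}
Each kick changes $w-\bar w$ by at most $C/N$ in $H^{-1}$. By the energy estimate and \eqref{e:scales},
\[
\|u-\bar u\|_{L^2}\le C\tau e^{R\tau}/N\le N^{-4/5}.
\]
Both velocities are $R$-Lipschitz, so $\|u-\bar u\|_\infty\le CN^{-2/5}$ by interpolation. Hence $|X_t-\bar X_t|\le r:=N^{-1/4}$. Mollifying at scale $r$ gives
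\[
\|w-\bar w\|_\infty\le C\Omega_*(r)+Cr^{-2}N^{-4/5}\le C\phi .
\]
Thus $f=w(t,X_t+\cdot\,)-\bar w(t,\bar X_t+\cdot\,)$ satisfies $\|f\|_\infty\le C\phi$. Since $A(t)-\bar A(t)=\nabla\K f(0)$, the claim follows from \eqref{e:log}.
\end{proof}

The second lemma identifies the effect of a single ripple coefficient over the shorter time $\ell$, with an error much smaller than $\phi$.

\begin{lemma}\label{l:kick}
Let $1\le n<\tau$, let $\kappa\in\{(N,0),(0,N)\}$, and write $z=z_{\kappa,n}$. Let $A^0$ be the function obtained in place of $A$ when this one coefficient is replaced by zero. Let $\kappa_t$ solve $\dot\kappa_t=-\bar A(t)^T\kappa_t$ with $\kappa_n=\kappa$. Then, for $n\le t\le\min(n+\ell,\tau)$,
\[
A(t)-A^0(t)=\phi\re\bigl(ze^{i\kappa\cdot X_n}\bigr)\,e^{-\alpha(t-n)}\,\frac{\kappa_t^\perp\otimes\kappa_t}{|\kappa_t|^2}+O\bigl(L^C\phi^{1+2s/3}\bigr).
\]
\end{lemma}

\begin{proof}
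Let $w^0$, $u^0$ and $X^0_t$ correspond to $A^0$.

\smallskip
\emph{The two flows are close.} The difference $v=u-u^0$ solves
\[
\partial_tv+u\cdot\nabla v+v\cdot\nabla u^0+\alpha v+\nabla P=0,\qquad-\Delta P=\dv(v\cdot\nabla u+v\cdot\nabla u^0),
\]
and $\|v(n)\|_\infty\le\phi/N$. Take $p=16/\sigma$. The Calder\'on--Zygmund inequality gives $\|\nabla P\|_{L^p}\le C\|v\|_{L^p}$, so $\|v(t)\|_{L^p}\le L^C\phi/N$ on our time interval. Interpolating with the Lipschitz bound,
\[
\|v(t)\|_\infty\le C\|v(t)\|_{L^p}^{p/(p+2)}\le L^C\phi^{3/4}/N .
\]
Between any two times of the interval, the flows of $u$ and $u^0$ and their inverses therefore differ by at most $d=\phi^{2/3}/N$.

\smallskip
\emph{The vorticity common to both solutions.} Let $Y$ be the inverse of the flow of $u$ from time $n$ to time $t$. Write $w(t)=\hat w+\zeta$, where
\[
\zeta=\phi\,e^{-\alpha(t-n)}\re\bigl(ze^{i\kappa\cdot Y}\bigr).
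\]
The functions $\hat w$ and $w^0(t)$ are both obtained by damping and transporting $w^0_n$ and the later kicks. The first is transported by $u$ and the second by $u^0$. Hence
\[
\|\hat w(X_t+\cdot\,)-w^0(t,X_t^0+\cdot\,)\|_\infty\le C\ell\,\Omega_*(d)\le C\ell\,\phi^{1+2s/3}.
\]
By \eqref{e:log}, $\nabla\K\hat w(X_t)=A^0(t)+O(L^C\phi^{1+2s/3})$.

\smallskip
\emph{The added wave.} It remains to compute $\nabla\K\zeta(X_t)$. We use the coordinate $y=x-X_t$, and put $\kappa'=DY(X_t)^T\kappa$ and
\[
\zeta_1(y)=\phi\,e^{-\alpha(t-n)}\re\bigl(ze^{i\kappa\cdot X_n}e^{i\kappa'\cdot y}\bigr).
\]
Note that $L^{-C}N\le|\kappa'|\le L^CN$. By \eqref{e:omegastar} and the Schauder estimate, $\|\nabla u\|_{C^s}\le C\phi N^s$. Thus $DY$ has $C^s$ seminorm at most $L^C\phi N^s$. For $|y|\le r:=\phi^{-1/4}/N$, the phases of $\zeta$ and $\zeta_1$ then differ by at most $L^C\phi(Nr)^{1+s}\le\phi^{1/2}$.

Let $\chi$ be a standard cutoff, equal to one for $|y|\le r/2$ and to zero for $|y|\ge r$. Let $\psi=-\chi\zeta_1/|\kappa'|^2$, and decompose
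\[
\zeta=\Delta\psi+(\chi\zeta-\Delta\psi)+(1-\chi)\zeta .
\]
The first term contributes exactly
\[
\nabla\nabla^\perp\psi(0)=\zeta_1(0)\,\frac{\kappa'^\perp\otimes\kappa'}{|\kappa'|^2}.
\]
For the second term, $\Delta\psi=\chi\zeta_1+O(L^C\phi/(Nr))$. So this term is $O(L^C\phi^{5/4})$ in $L^\infty$, and its Lipschitz norm is at most $L^CN$. By \eqref{e:log}, it contributes $O(L^C\phi^{5/4})$.

For the third term, \eqref{e:piola} shows that $\zeta=\dv V$ with $\|V\|_\infty\le L^C\phi/N$. Integrating by parts against the kernel of $\nabla\K$ bounds its contribution by $C\|V\|_\infty/r\le L^C\phi^{5/4}$.

Finally, $\kappa'$ solves the same equation as $\kappa_t$ with $A$ in place of $\bar A$. By Lemma~\ref{l:coarse}, their directions differ by at most $L^C\phi$. Since $2s/3<1/4$, the lemma follows.
\end{proof}

\subsection{Controlling the wave vector: Proof of Proposition~\ref{p:wave}}\label{s:wave}

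Divide $[0,\tau]$ into $J=\tau/\ell$ blocks $[j\ell,(j+1)\ell]$. Let $\F_j$ be generated by all the coefficients that do not belong to the ripple, at all times, together with the ripple coefficients up to time $j\ell$. Then the whole path $\bar A$ is $\F_0$-measurable. Let $\theta_j$ be the angle of $k_{j\ell}$, which is $\F_j$-measurable.

On block $j$, let $G_t$ solve $\dot G_t=-\bar A(t)^TG_t$ with $G_{j\ell}=I$. It has determinant one. Let $T_j$ be the action of $G_{(j+1)\ell}$ on angles, and put
\[
\m_j(\theta)=\max_{j\ell\le t\le(j+1)\ell}|G_te(\theta)|^2\in[1,L^C].
\]
The functions $T_j$, $\log T_j'$ and $\log\m_j$ are $\F_0$-measurable, and their Lipschitz constants are at most $L^C$.

The next lemma says that the ripple spreads the direction over a window. The width of this window is, up to a factor $C\ell L$, as large as the greatest deflection that the ripple can cause.

\begin{lemma}\label{l:block}
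There is a constant $C_1\ge1$ such that, with $\rho_j=C_1\ell L\phi\,\m_j$ and $\eps=\phi^{1+s/2}$, the following holds. The angle $\vartheta=T_j^{-1}(\theta_{j+1})$ satisfies
\begin{equation}\label{e:window}
|\vartheta-\theta_j|\le\rho_j(\theta_j),\qquad|k_{(j+1)\ell}|^{-2}\le2\,T_j'(\vartheta)\,|k_{j\ell}|^{-2},
\end{equation}
and, for every arc $I$ of length $\eps$,
\begin{equation}\label{e:spread}
\Prob(\vartheta\in I\mid\F_j)\le\frac{C\eps}{\phi\,\m_j(\theta_j)}.
\end{equation}
\end{lemma}

\begin{proof}
On the block, write $k_t=G_th_t$ and $E=A-\bar A$. Then $\dot h_t=-G_t^{-1}E^TG_th_t$. By Lemma~\ref{l:coarse}, $h_t$ differs from $h_{j\ell}=k_{j\ell}$ by a relative error of at most $L^C\phi$. Together with \eqref{e:liouville}, this gives the second bound in \eqref{e:window}.

The angle $\vartheta_t$ of $h_t$ goes from $\theta_j$ to $\vartheta$. Since $G_t$ preserves the cross product,
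\[
\dot\vartheta_t=-G_te(\vartheta_t)\times E^TG_te(\vartheta_t).
\]
With $\bar k_t=G_te(\theta_j)$, it follows that
\begin{equation}\label{e:angle}
\vartheta=\theta_j-\int_{j\ell}^{(j+1)\ell}\bar k_t\times E(t)^T\bar k_t\,dt+O(L^C\phi^2).
\end{equation}
The first bound in \eqref{e:window} now follows from Lemma~\ref{l:coarse}.

For \eqref{e:spread}, choose an integer $n$ with $j\ell<n<(j+1)\ell$ and $|\bar k_n|^2\ge e^{-2R}\m_j(\theta_j)$. Then choose a ripple mode $\kappa$ with $(\kappa\times\bar k_n)^2\ge\frac12N^2|\bar k_n|^2$. Both choices can be made $\F_j$-measurably.

Let $\vartheta^0$ be the value of $\vartheta$ when $z=z_{\kappa,n}$ is replaced by zero. Subtract the two instances of \eqref{e:angle} and apply Lemma~\ref{l:kick}. The vectors $\kappa_t$ and $\bar k_t$ solve the same trace-free linear equation, so $\kappa_t\times\bar k_t$ is constant. We obtain
\[
\vartheta=\vartheta^0+\phi\,\Gamma\re\bigl(ze^{i\kappa\cdot X_n}\bigr)+O\bigl(L^C\phi^{1+2s/3}\bigr),
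\qquad
\Gamma=(\kappa\times\bar k_n)^2\int_n^{(j+1)\ell}\frac{e^{-\alpha(t-n)}}{|\kappa_t|^2}\,dt .
\]
The error is smaller than $\eps$. The integrand in $\Gamma$ is positive, and the contribution of $[n,n+1]$ alone gives $\Gamma\ge c\,\m_j(\theta_j)$.

Now condition on all the coefficients other than $z$. This fixes $\vartheta^0$, $\Gamma$ and $X_n$. Since $z$ has a bounded density on the unit disc, $\re(ze^{i\kappa\cdot X_n})$ has a density bounded by a constant. This proves \eqref{e:spread}.
\end{proof}

We now combine the blocks. For a function $U\ge0$ on the circle, let $U^*(\theta)=\sup_{|\theta'-\theta|\le\phi}U(\theta')$. Define $\F_0$-measurable functions by $U_J=1$ and
\begin{equation}\label{e:U}
U_j(\theta)=\frac{C_2}{\phi\,\m_j(\theta)}\int_{|\vartheta-\theta|\le2\rho_j(\theta)}T_j'(\vartheta)\,U_{j+1}^*(T_j\vartheta)\,d\vartheta .
\end{equation}
We claim that, if the constant $C_2$ is large enough,
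\begin{equation}\label{e:induct}
\E\bigl(|k_\tau|^{-2}\mid\F_j\bigr)\le|k_{j\ell}|^{-2}\,U_j(\theta_j).
\end{equation}

This is clear for $j=J$. Assume it for $j+1$. By \eqref{e:window}, the left side of \eqref{e:induct} is at most $2|k_{j\ell}|^{-2}\E(g(\vartheta)\mid\F_j)$, where $g=T_j'\cdot U_{j+1}\circ T_j$. Since $L^C\eps\le\phi$, we have
\[
g(\vartheta)\le2\,T_j'(\vartheta')\,U^*_{j+1}(T_j\vartheta')\qquad\text{whenever }|\vartheta'-\vartheta|\le\eps/2 .
\]
Averaging over such $\vartheta'$ and taking the conditional expectation gives
\[
\E\bigl(g(\vartheta)\mid\F_j\bigr)\le\frac2\eps\int T_j'(\vartheta')\,U_{j+1}^*(T_j\vartheta')\,\Prob\bigl(|\vartheta-\vartheta'|\le\eps/2\mid\F_j\bigr)\,d\vartheta' .
\]
The probability is bounded by \eqref{e:spread}. By \eqref{e:window}, it vanishes unless $|\vartheta'-\theta_j|\le2\rho_j(\theta_j)$. This proves \eqref{e:induct}.

It remains to bound $U_0$. We have $\phi\le\rho_j\le L^C\phi$, so $\m_j$ varies by at most a factor of two on arcs of length $20\max\rho_j$. Therefore \eqref{e:U} implies
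\[
U_j^*(\theta)\le\frac{C}{\phi}\int_{|\vartheta-\theta|\le10\rho_j(\vartheta)}\frac{T_j'(\vartheta)\,U_{j+1}^*(T_j\vartheta)}{\m_j(\vartheta)}\,d\vartheta .
\]
Integrate in $\theta$, and then change variables by $T_j$. This step is where the preservation of area enters, through \eqref{e:liouville}, and it gives
\[
\int U_j^*\,d\theta\le C\ell L\int U^*_{j+1}\,d\theta .
\]
For large $N$ we have $C\ell L\le L^2\le e^{\alpha_0\ell/2}$. Also $\sup U_0\le\phi^{-1}\int U_0^*\,d\theta$. By \eqref{e:induct} and \eqref{e:scales}, we conclude that
\[
\E|k_\tau|^{-2}\le2\pi\,\phi^{-1}e^{\alpha_0\tau/2}\le2\pi\,e^{3\alpha_0\tau/4}\le e^{\alpha_0\tau}. \qquad\qed
\]

\section{Discussion and conclusion}\label{s:disc}

The results above show that the ergodicity of a damped two-dimensional fluid does not depend on viscous smoothing. Several questions remain open.

Is the ripple necessary? We expect not. It was used only to prove Proposition~\ref{p:wave}. The rest of the argument applies to any spectrum for which $e^{-2\alpha\tau}\E|k_\tau|^{-2}$ is uniformly small at some time $\tau$, provided that enough low modes are forced.

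Does the result hold for Gaussian forces that are white in time? The mechanism does not seem to be specific to kicks. However, the deterministic bound $R$ would have to be replaced by a random one, and we have not carried this out.

Can the number of forced modes be made independent of the friction, in the way that it is independent of the viscosity in \cite{HM06}? This would require a hypoelliptic substitute for condition {\bf B2}.

Finally, our constants are not effective, because $N_1$ comes from a compactness argument. It would be interesting to know how the mixing rate behaves as $\alpha\to0$.

\appendix
\section{A priori estimates}\label{s:app}

Spaces defined by a Dini condition were used for the Euler equations in \cite{Koc02}. The point here is that friction gives a bound that is uniform in time, however small $\alpha_0$ is.

\begin{proof}[Proof of Lemma~\ref{l:apriori}]
For $0\le t<1$ we have $w(t)=e^{-\alpha t}S_{0,t}w_0$, with $S$ as in \eqref{e:FK}. It suffices to consider this one step, followed by a kick.

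\smallskip
\emph{Point 1.} The operator $S_{0,t}$ is a contraction on $L^\infty$, and $\|\eta_n\|_\infty\le M$. Hence $\|w_1\|_\infty\le e^{-\alpha_0}\|w_0\|_\infty+M$, which gives both assertions.

\smallskip
\emph{Point 2.} For vorticities in $\mathcal B$, the velocity has modulus $CM_1r\log(10/r)$; see \cite{MP94}. Hence, for $t\le1$, the maps $X_{0,t}^{-1}$ have modulus $\Theta_0$ with $\gamma=e^{-CM_1}$. By \eqref{e:FK}, $S_{0,t}$ turns a modulus $\omega$ into $\omega\circ\Theta_0$. Apply it separately to $w'$ and $w''$, and use the identity
\begin{equation}\label{e:fixed}
\omega_q+e^{-\alpha_0}\,\Omega_q^i\circ\Theta_i=\Omega_q^i
\end{equation}
with $i=0$.

\smallskip
\emph{Point 3.} A change of variables gives
\[
|\omega\circ\Theta_0|\le(4/\gamma)|\omega|,\qquad|\omega(e^b\,\cdot\,)|\le(1+b)|\omega|\quad(b\ge0).
\]
Therefore
\[
|\Omega_q^1|\le C\|q\|\,\Sigma(R),\qquad\Sigma(R)=\sum_{a\ge0}e^{-\alpha_0a}\min\bigl((4/\gamma)^a,\,1+aR\bigr).
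\]
By dominated convergence, $\Sigma(R)/R\to0$ as $R\to\infty$.

Let $w_0\in\X_q$. By the argument for Point 2, $w(t)$ has modulus $\Omega_q^1\circ\Theta_0$ for $t<1$. So \eqref{e:dini} gives $\|\nabla u(t)\|_\infty\le C'(1+\Sigma(R))$, where $C'$ depends only on $\alpha_0$ and $M$. Choose $R\ge2$ so large that the right side is at most $R$.

The maps $X_{0,t}^{-1}$ are then $e^R$-Lipschitz, so they have modulus $\Theta_1$. Thus $w(t)$ has modulus $e^{-\alpha_0t}\,\Omega_q^1\circ\Theta_1$. By \eqref{e:fixed} with $i=1$, we get $w_1\in\X_q$.

\smallskip
The last statement of the lemma follows from the bound on $|\Omega^1_q|$ above and from $\sup\omega_q\le2\|q\|$.
\end{proof}

\end{document}
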